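\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}[theorem]{Open Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\W}{\textsf{W}[1]}
\newcommand{\MDP}{\textsf{MDP}}
\newcommand{\SVP}{\textsf{SVP}}
\newcommand{\mdp}{\textsc{GapMDP}}
\newcommand{\svp}{\textsc{GapSVP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Parameterized Inapproximability of Even Set and\\ Shortest Vector Problem near the Algorithmic Threshold}
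\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{$k$-Even Set} problem, or parameterized \emph{Minimum Distance Problem}, asks whether a linear code of length $N$ has a nonzero word of weight at most $k$. Bhattacharyya et al.\ (JACM 2021) proved it \W-hard to approximate within every constant factor. In the other direction, information set decoding achieves the factor $N^{1-C/k}$ in fixed parameter tractable (FPT) time, for every constant $C$. We show that, over every finite field, no FPT algorithm achieves the factor
\[
N^{1-\eps(k)},\qquad \eps(k)=2^{-c\sqrt{\log k}},
\]
for some constant $c>0$, provided that $t$-Clique requires randomized time $n^{t^{\Omega(1)}}$. The hard and the easy values of $1/\eps(k)$ are thus quasi-polynomially related.

We prove the same for the \emph{$k$-Shortest Vector Problem} in every $\ell_p$ norm, $1\le p<\infty$, with the factor $N^{(1-\eps(k))/p}$. We also show that this problem is \W-hard, under randomized reductions, to approximate within $N^{1/p-\eps}$ for every constant $\eps>0$. The exponent $1/p$ is best possible unless the absence of a clique has an interactive proof with an FPT verifier.
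\end{abstract}

\section{Introduction}

The distance of a linear code determines how many errors it can correct. In the \emph{Minimum Distance Problem} (\MDP) we are given a code $\cC\subseteq\F_q^N$ and an integer $k$, and must decide whether $\cC$ has a nonzero word of Hamming weight at most $k$. For $q=2$ this is the \emph{Even Set} problem. Its lattice analogue, the \emph{Shortest Vector Problem} (\SVP), asks whether a lattice in $\Z^N$ has a nonzero vector $x$ with $\|x\|_p^p\le k$. We write $k$-\MDP\ and $k$-\SVP\ when $k$ is the parameter.

Downey and Fellows~\cite{DF99} asked whether these two problems are fixed parameter tractable (FPT). Bhattacharyya, Bonnet, Egri, Ghoshal, Karthik, Lin, Manurangsi and Marx~\cite{BBE21} showed that both are \W-hard under randomized reductions. Their proof rules out every constant approximation factor for binary $k$-\MDP, and some constant factor for $k$-\SVP\ with $p>1$. Bennett, Cheraghchi, Guruswami and Ribeiro~\cite{BCGR23} extended the first result to all finite fields and the second to all constant factors; for all constant factors when $p=1$, see~\cite{KL26}. Reductions with one-sided error~\cite{HO26} and deterministic reductions~\cite{HLLO26} followed. Another line of work sharpens the running time lower bounds at constant factors~\cite{Man20,LLL24,GLZ26}. To our knowledge, none of these papers reaches a factor polynomial in $N$.

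Without a parameter, much larger factors are known. Hair and Sahai~\cite{HS26} recently proved that \MDP\ is NP-hard to approximate within $N^{1-\eps}$, and \SVP\ within $N^{\max\{1/p,1/2\}-\eps}$, for every constant $\eps>0$. The threshold $k$ in their instances grows with the input, so their result says nothing about FPT algorithms.

On the algorithmic side, information set decoding~\cite{Pra62} approximates $k$-\MDP\ within $N^{1-\eps}$ in time $2^{O(k)}N^{\eps k+O(1)}$ (Proposition~\ref{prop:isd}). This is FPT when $\eps=O(1/k)$. The natural scale for the problem is therefore one in which $\eps$ tends to zero as $k$ grows.

\begin{question}\label{q:mdp}
For which functions $\eps(k)\to0$ can $k$-\MDP\ be approximated within $N^{1-\eps(k)}$ in FPT time?
\end{question}

For lattices, even the leading exponent has to be determined.

\begin{question}\label{q:svp}
For which exponents $e$ is $k$-\SVP\ in the $\ell_p$ norm \W-hard to approximate within $N^{e}$?
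\end{question}

\subsection{Our Results}

Our main result answers Open Question~\ref{q:mdp} up to a quasi-polynomial. It rests on the assumption that the exponent of Clique grows at least like a small power of the clique size.

\begin{hypothesis}\label{hyp}
There is a constant $a>0$ such that no randomized algorithm decides whether an $n$-vertex graph has a $t$-clique in time $f(t)\cdot n^{O(t^a)}$, for any computable $f$.
\end{hypothesis}

This asks for much less than the customary $n^{\Omega(t)}$ bound, which is a consequence of the Exponential Time Hypothesis~\cite{CHKX06}. We do not assume the latter; \cite{HS26} refers to recently announced refutations of it.

\begin{theorem}[Informal; see Theorem~\ref{thm:main}]\label{thm:intro-main}
Under Hypothesis~\ref{hyp} there is a constant $c>0$ such that the following holds with $\eps(k)=2^{-c\sqrt{\log k}}$. Over every finite field, no randomized FPT algorithm can distinguish, given a code of length $N$ and an integer $k$, between
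\begin{itemize}
\item the distance of the code is at most $k$, and
\item the distance of the code is more than $N^{1-\eps(k)}\cdot k$.
\end{itemize}
The same holds for lattices in every $\ell_p$ norm, $1\le p<\infty$, with $\|\cdot\|_p^p$ in place of the Hamming weight.
\end{theorem}

The reduction behind this theorem is unconditional (Theorem~\ref{thm:reduction}). It turns $t$-Clique into an instance with gap $N^{1-\eps}$ whose parameter $k=(t/\eps)^{O(\log t)}$ is only quasi-polynomial in $t/\eps$. So it also has consequences under weaker assumptions. For example, an FPT algorithm for $\eps(k)=1/\log k$ would solve $t$-Clique in time $f(t)\cdot n^{O(\log^3t)}$.

Our second result answers Open Question~\ref{q:svp}.

\begin{theorem}[Informal; see Theorem~\ref{thm:svp}]\label{thm:intro-svp}
For all constants $p\ge1$ and $\eps>0$, it is \W-hard under randomized reductions to approximate $k$-\SVP\ in the $\ell_p$ norm within $N^{1/p-\eps}$.
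\end{theorem}

At the factor $N^{1/p}$, NO instances have a two-message interactive proof with an FPT verifier (Proposition~\ref{prop:gg}), and \W-hardness would give such a proof for the absence of a clique. Thus for $p>2$ the threshold exponent is $1/p$, whereas without a parameter it is $1/2$.

We fall short of the cleanest conceivable answer to Open Question~\ref{q:mdp}, namely \W-hardness whenever $k\cdot\eps(k)\to\infty$. The range between $1/k$ and $2^{-c\sqrt{\log k}}$ stays open, and Hypothesis~\ref{hyp} is stronger than $\W\ne\textsf{FPT}$. Section~\ref{sec:open} returns to both points.

\subsection{Organization of the paper}

Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:prelim} contains definitions and a lemma on hashing polynomials. Section~\ref{sec:seeded} constructs the gadget that both reductions use. We prove Theorem~\ref{thm:intro-svp} in Section~\ref{sec:svp} and Theorem~\ref{thm:intro-main} in Section~\ref{sec:main}. Section~\ref{sec:open} lists open questions, and Appendix~\ref{app} gives the two upper bounds.

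\section{Proof Overview}\label{sec:overview}

\subsection{Lossless hashing and the parameter}

Suppose that we could afford one coordinate for every candidate clique. We would then forbid the coordinates of the non-cliques and be done. To save space we hash the candidates into a smaller set. This is safe if a sparse vector never hashes to zero. The hash $g\mapsto g\bmod(X-s)^r$ on polynomials has this property for most \emph{seeds} $s$, even on sets almost as large as its range. This is a theorem of Kalev and Ta-Shma~\cite{KT22}, who follow the method of~\cite{GUV09}. Hair and Sahai~\cite{HS26} use the same bound to control collisions between tables of polynomials, measuring all errors against the largest table. We use it in that way too.

Two obstacles arise in the parameterized setting. First, the number of seeds grows with the input, so a YES vector with one entry per seed is too heavy. Second, the linear constraints must verify that the hashed vectors come from a common sparse vector, and no table may be much longer than the range of the hash.

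\subsection{Seeded codes}

We overcome the first obstacle by letting the hard instance choose the seeds. A \emph{seeded code} is a code whose coordinates are labelled by seeds from a field $\F_Q$. In the YES case it has a word of weight $t^{O(1)}/\beta$. In the NO case every nonzero word meets more than $Q^{1-\beta}$ seeds. Thus an honest vector pays for few seeds, while a cheating vector is tested on many.

Our construction starts from the rank-one test of~\cite{AK14,BGLR25} and creates a gap by random deletion, in the spirit of Khot's sparsification~\cite{Khot05}. Placing a seeded code at each vertex of a random Cayley graph~\cite{AR94}, as in expander codes~\cite{Tan81,SS96}, already proves Theorem~\ref{thm:intro-svp}. However, the parameter of that reduction is exponential in $t$.

\subsection{Verifying a hash with logarithmically many seeds}

For Theorem~\ref{thm:intro-main} we describe a candidate clique by $m=O(t^2)$ labels. Each table shows one label in the clear and adds the hashes of all other labels into one \emph{state}. The seeds come from several copies of the seeded code, which we call \emph{slots}. Each slot multiplies the YES weight by a polynomial in $t/\eps$, so we can afford only $O(\log t)$ of them.

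We arrange the labels in a binary tree and recover larger and larger blocks of them. Suppose that we can recover the left half of a block while the right half is hashed with one slot, and the right half while the left half is hashed with another. The two hashes commute, so the two descriptions can be matched entry by entry. A similar square of commuting lossless maps appears in the locally testable codes of Lin and Hsieh~\cite{LH22}. The matching alone does not suffice for us, because the right half matched to a given left half might vary with the seed. We exclude this with a short \emph{tag}, computed from a third slot. Each level of the tree needs only a constant number of new slots, which gives the quasi-polynomial parameter.

\section{Preliminaries}\label{sec:prelim}

\textbf{Notation.} Logarithms are binary, and $f$ denotes a computable function. Every reduction starts from an $n$-vertex graph $G$ and an integer $t\ge3$. By adding isolated vertices we assume that $n$ exceeds a suitable computable function of the other parameters, and we then say that \emph{$n$ is large}. The notation $O_t(\cdot)$ hides factors that depend on those parameters but not on $n$. Randomized algorithms and reductions may err on either side with probability $1/3$.

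\subsection{Minimum Distance Problem and Shortest Vector Problem}

In the following problems, $\eps$ is a constant or a function of $k$.

\begin{framed}
\noindent Gap Minimum Distance Problem ($\mdp_{q,\eps}$)

\noindent\textbf{Input:} A generator matrix of a code $\cC\subseteq\F_q^N$ and an integer $k\ge1$

\noindent\textbf{Parameter:} $k$

\noindent\textbf{Question:} Decide which of the following holds.
\begin{itemize}
\item (YES) Some nonzero $x\in\cC$ has weight at most $k$.
\item (NO) Every nonzero $x\in\cC$ has weight more than $N^{1-\eps}k$.
\end{itemize}
\end{framed}

The problem $\svp_{p,\eps}$ is defined in the same way, with a basis of a full-rank lattice in $\Z^N$ as input and $\|x\|_p^p$ in place of the weight. Its gap in the $\ell_p$ norm is $N^{(1-\eps)/p}$.

\subsection{Linear Systems}

We treat codes and lattices together. A \emph{system} is an integer matrix $H$, whose columns are called unknowns. We work in one of two settings.
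\begin{itemize}
\item In the \emph{code setting}, $P$ is a fixed prime and $R=\F_P$.
\item In the \emph{lattice setting}, $P$ is the least prime that is at least $t^{2t^2}$, and $R=\Z$.
\end{itemize}
A \emph{solution} is a vector $x$ over $\F_P$ with $Hx=0$. The \emph{distance} of $H$ is the least weight of a nonzero solution, or $\infty$ if there is none. A \emph{signed solution} is a nonzero vector $x$ with entries in $\{0,\pm1\}$ such that $Hx=0$ over $R$.

\begin{lemma}\label{lem:transfer}
Let $H$ have $N$ unknowns and let $D\ge1$ be an integer. In polynomial time we can compute a code of length $N$ over any fixed finite field of characteristic $P$ (in the code setting), or a full-rank lattice in $\Z^N$ (in the lattice setting), with the following properties.
\begin{itemize}
\item It contains every signed solution of $H$.
\item If $H$ has distance more than $D$, then each nonzero vector $x$ in it has weight more than $D$, respectively $\|x\|_p^p>D$ for all $p\ge1$.
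\end{itemize}
\end{lemma}

\begin{proof}
For the code take the kernel of $H$. Expanding a nonzero codeword in a basis over $\F_P$ gives a nonzero solution inside its support.

For the lattice take $\{x\in\Z^N:Hx\equiv0\pmod\Lambda\}$, where $\Lambda>ND\max_{i,j}|H_{ij}|$. A nonzero lattice vector either has an entry of absolute value more than $D$, or satisfies $Hx=0$ over $\Z$. In the second case, dividing $x$ by a power of $P$ and reducing modulo $P$ gives a nonzero solution inside its support.
\end{proof}

We will apply the lemma with $D=\lceil N^{1-\eps}k\rceil$ or larger.

\subsection{Hashing Polynomials}

The next lemma is a form of the expansion bound of Kalev and Ta-Shma~\cite{KT22}. We include a proof, which follows their method.

\begin{lemma}\label{lem:kt}
Let $Q$ be a prime and let $r,d,M$ be positive integers with $d,M\le Q$. Let $U\subseteq\F_Q[X]$ be a set of fewer than $d^r/2$ polynomials of degree less than $M$. There are sets $\Bad(g)\subseteq\F_Q$ of size at most $2rdM$, for $g\in U$, such that
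\[
g\ne\tilde g\ \text{ and }\ g\equiv\tilde g\pmod{(X-s)^r}\quad\Longrightarrow\quad s\in\Bad(g)\cup\Bad(\tilde g).
\]
\end{lemma}

\begin{proof}
It suffices to find one $g\in U$ that is congruent to another element of $U$ for at most $2rdM$ values of $s$. We can then let $\Bad(g)$ be the set of these values, remove $g$, and use induction.

Consider polynomials $T(X,Y_0,\dots,Y_{r-1})$ of degree less than $rdM$ in $X$ and less than $d$ in each $Y_i$. Write $T[g]=T(X,g,g',\dots,g^{(r-1)})$. This has degree less than $2rdM$. Requiring $T[g]=0$ for all $g\in U$ thus imposes at most $2rdM|U|<rdM\cdot d^r$ linear conditions, so some nonzero $T$ satisfies them. Choose one of least total degree in the $Y_i$. It involves some $Y_i$; let $j$ be the largest such index and put $T_j=\partial T/\partial Y_j$. Since $d\le Q$, we have $T_j\ne0$. By minimality, $T_j[g]\neq0$ for some $g\in U$.

Let $s$ be a non-root of $T_j[g]$. Suppose that $\tilde g\in U\setminus\{g\}$ and that $\tilde g-g$ vanishes at $s$ to order exactly $e\ge r$. As $e<M\le Q$, its $i$-th derivative vanishes to order exactly $e-i$ for $i\le j$. Expand $T[\tilde g]-T[g]$ in these derivatives. The term $T_j[g]\cdot(\tilde g-g)^{(j)}$ has order $e-j\ge1$ at $s$, and every other term has larger order. This contradicts $T[\tilde g]=T[g]=0$. So $g$ collides only at roots of $T_j[g]$.
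\end{proof}

\section{Seeded Codes}\label{sec:seeded}

Throughout the paper, $k_0=t^4$ and $\kappa=k_0(k_0+1)$. In this section we prove the following, in both settings.

\begin{theorem}\label{thm:seeded}
Given $G$, $t$ and a rational $\beta\in(0,1)$, a randomized algorithm running in time $f(t,\beta)\cdot n^{O(1)}$ outputs a prime $Q$ with $n^{1/(2\kappa)}\le Q\le n^{1/\kappa}$, a system $H_S$ whose unknowns form a set $S$ of size $n^{61}$, a map $\sigma:S\to\F_Q$, and an integer $K=t^{O(1)}/\beta$. With probability $1-o(1)$ the following holds.
\begin{itemize}
\item (YES) If $G$ has a $t$-clique, then $H_S$ has a signed solution of weight at most $K$.
\item (NO) Otherwise, $\sigma$ takes more than $Q^{1-\beta}$ values on the support of every nonzero solution.
\end{itemize}
\end{theorem}

The proof has three steps. We first obtain a system without a gap, then create a gap, and finally assign the seeds.

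\subsection{Reducing Clique to a System without a Gap}

\begin{lemma}\label{lem:exact}
In randomized time $f(t)\cdot n^{O(1)}$ we can compute a system $H_0$ with at most $n^{30}$ unknowns such that, with probability $1-o(1)$, it has a signed solution of weight at most $k_0$ if $G$ has a $t$-clique, and distance more than $k_0$ otherwise.
\end{lemma}

\begin{proof}
Let $b=t^2$ and $E=[b]\times V(G)\times[n^9]$. We call the first component of an element of $E$ its \emph{group}. Color the groups with $t$ colors, using each color $t$ times. Every element is \emph{compatible} with itself. Two distinct elements are compatible if their groups differ and their vertices are equal (when the colors agree) or adjacent (when the colors differ).

Let $\mu$ be the largest integer with $P^\mu\le n^{9b-1}$, and choose $A\in\{0,\dots,P-1\}^{\mu\times E}$ uniformly. The unknowns are the entries at compatible pairs of an $E\times E$ matrix $Z$, whose other entries are zero. The equations are $Z=Z^\top$ and $AZ=0$. There are at most $b^2n^{20}$ unknowns.

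\textbf{(YES Case)} Fix a clique with one vertex for each color. There are $n^{9b}$ vectors $x\in\{0,1\}^E$ that select one element in each group, carrying the vertex of that color. Any two of them are linearly independent, so the events $Ax\equiv0\pmod P$ are pairwise independent. The expected number that occur is at least $n$. By Chebyshev's inequality, one occurs with probability at least $1-1/n$. In the code setting, $Z=xx^\top$ is then a signed solution of weight $b^2=k_0$.

In the lattice setting we have $Ax=P\gamma$ for some $\gamma\in\{0,\dots,b-1\}^\mu$. Since $P\ge b^b$, there are at most $b^\mu\le P^{\mu/b}\le n^9$ candidates for $\gamma$. For each candidate, subtract $P\gamma$ from all columns of $A$ in the first group, and form the system above. Let $H_0$ be the direct sum of these systems. One of them is solved by $xx^\top$ over $\Z$, and all of them agree modulo $P$.

\textbf{(NO Case)} We have $P^{-\mu}=O_t(n^{1-9b})$. By union bounds, with probability $1-o(1)$ the kernel of $A$ modulo $P$ contains none of the following.
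\begin{enumerate}
\item A nonzero vector of weight at most $0.8b$. There are $O_t(n^{8b})$ candidates.
\item Two independent vectors with joint support of size at most $1.6b$. There are $O_t(n^{16b})$ candidate pairs, each lying in the kernel with probability $P^{-2\mu}$.
\item A nonzero vector of weight at most $b-t$ that involves at most $t$ vertices. There are $O_t(n^{t+9(b-t)})$ candidates.
\end{enumerate}
Let $Z$ be a nonzero solution. If it has rank one, it is a multiple of $xx^\top$ with $Ax=0$, and the support of $x$ is pairwise compatible. This support has at most one element per group and one vertex per color. It misses a color, because $G$ has no $t$-clique. This is excluded by item~3. If $Z$ has rank at least two, then it has more than $1.6b$ nonzero rows by item~2, each of weight more than $0.8b$ by item~1. So its weight exceeds $b^2$.
\end{proof}

\subsection{Creating a Gap}

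\begin{lemma}\label{lem:gap}
In randomized time $f(t)\cdot n^{O(1)}$ we can compute a system $H_1$ with at most $n^{60}$ unknowns such that, with probability $1-o(1)$, it has a signed solution of weight $t^{O(1)}$ if $G$ has a $t$-clique, and distance more than $n^{1/\kappa}$ otherwise.
\end{lemma}

\begin{proof}
Put $Y=n^{30}$, $h=4\kappa$ and $e=\lceil\log_PY\rceil$. Write a Vandermonde matrix over $\F_{P^e}$ with $h$ rows and $Y$ columns in a basis over $\F_P$. This gives $A\in\{0,\dots,P-1\}^{he\times Y}$, any $h$ columns of which are independent modulo $P$.

Consider matrices with rows indexed by the unknowns of $H_0$ and columns indexed by $[Y]$. Keep each entry as an unknown independently with probability $\rho$, and fix the other entries to zero. Here $\rho$ is the largest power of $1/2$ that is at most $Y^{-(2k_0+1)/(2\kappa)}$. The equations of $H_1$ say that every column is in the kernel of $H_0$ and every row is in the kernel of $A$.

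\textbf{(YES Case)} Let $x$ be a signed solution of $H_0$ of weight at most $k_0$. Call a column \emph{good} if its entries on the support of $x$ were all kept. The columns are good independently, and the expected number of good ones is at least $2^{-k_0}Y^{1/(2k_0+2)}$. So with probability $1-o(1)$ there are at least $Y^{1/(4k_0)}$ of them.

Let $w=(8hk_0)^2$. Up to a factor depending on $t$, there are at least $Y^{w/(4k_0)}=Y^{2h\sqrt w}$ sets of $w$ good columns. The integer sum of $w$ columns of $A$ takes at most $(wP)^{he}=O_t(Y^{h(1+\log w)})$ values. Since $2\sqrt w>1+\log w$, two of the sets have the same sum. Let $x'$ be the difference of their indicator vectors. Then $x\otimes x'$ is a signed solution of weight at most $2k_0w$.

\textbf{(NO Case)} Consider the support of a nonzero solution of weight $w$. Each nonempty column has at least $k_0+1$ entries and each nonempty row has at least $h$. Such a set can be described by listing its columns, then its rows, and then its entries within these lists. So the expected number of such sets that are entirely kept is at most
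\[
Y^{w/(k_0+1)}\cdot Y^{w/h}\cdot w^{2w}\cdot\rho^w\le\bigl(w^2\,Y^{-1/(4\kappa)}\bigr)^w.
\]
For $w\le n^{1/\kappa}$ this is at most $n^{-5w/\kappa}$, and the sum over all such $w$ is $o(1)$.
\end{proof}

\subsection{Assigning the Seeds}

\begin{proof}[Proof of Theorem~\ref{thm:seeded}]
Let $d=\lfloor n^{1/\kappa}\rfloor$, let $Q$ be a prime in $[d/2,d]$, and let $\Delta=\lceil122\kappa/\beta\rceil$. Replace each unknown of $H_1$ by $\Delta$ copies that are required to be equal. Add unknowns that are required to be zero until there are $n^{61}$ in all. Choose $\sigma$ uniformly at random.

The YES weight is multiplied by $\Delta$. The probability that the copies of some $d$ unknowns of $H_1$ receive at most $Q^{1-\beta}$ distinct seeds is at most $n^{60d}\cdot2^Q\cdot Q^{-\beta\Delta d}\le(2/n)^d$. Together with Lemma~\ref{lem:gap}, this proves the NO case.
\end{proof}

\section{Parameterized Inapproximability of Shortest Vector Problem}\label{sec:svp}

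In this section we treat constant $\eps$.

\begin{theorem}\label{thm:svp}
For all constants $p\ge1$ and $\eps\in(0,1)$, $\svp_{p,\eps}$ is \W-hard under randomized reductions.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:seeded} in the lattice setting with $\beta=1/4$. Let $\Gamma=\F_2^\mu$, where $n^{63/\eps}\le2^\mu<2n^{63/\eps}$; we may assume that $1/\eps$ is an integer. Choose $e_s\in\Gamma$ uniformly and independently for $s\in\F_Q$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ every nontrivial character $\chi$ of $\Gamma$ satisfies $|\sum_s\chi(e_s)|\le Q^{2/3}$.

The new system has unknowns $x(u,v)$ for $u\in\Gamma$ and $v\in S$, and the equations
\[
H_S\,x(u,\cdot)=0,\qquad x(u,v)=x(u+e_{\sigma(v)},v).
\]
Thus $N=2^\mu n^{61}$. We set $k=2^KK$.

\textbf{(YES Case)} Let $x_S$ be a signed solution of $H_S$ of weight at most $K$. Let $\Gamma_0$ be the span of the $e_{\sigma(v)}$ with $x_S(v)\neq0$. Put $x(u,\cdot)=x_S$ for $u\in\Gamma_0$ and $x(u,\cdot)=0$ otherwise. This is a signed solution of weight at most $k$.

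\textbf{(NO Case)} Let $x$ be a nonzero solution and let $U=\{u:x(u,\cdot)\ne0\}$. Every $u\in U$ has more than $Q^{3/4}$ seeds $s$ with $u+e_s\in U$. By the expander mixing lemma,
\[
Q^{3/4}|U|\le\sum_s|U\cap(U+e_s)|\le Q|U|^2/2^\mu+Q^{2/3}|U|.
\]
For large $n$ this gives $|U|>2^\mu/n=N/n^{62}\ge\lceil N^{1-\eps}k\rceil$. Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

The proof applies verbatim in the code setting. Its parameter is exponential in $t$, and the next section removes this cost.

\section{Parameterized Inapproximability within $N^{1-o(1)}$}\label{sec:main}

We now prove our main theorem.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp}. There is a constant $c>0$ such that, for $\eps(k)=2^{-c\sqrt{\log k}}$, every prime power $q$ and every $p\ge1$, neither $\mdp_{q,\eps}$ nor $\svp_{p,\eps}$ has a randomized algorithm with running time $f(k)\cdot|I|^{O(1/\eps(k))}$ on inputs $I$. In particular, neither has a randomized FPT algorithm.
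\end{theorem}

It follows from the reduction below, which holds in both settings.

\begin{theorem}\label{thm:reduction}
Given $G$, $t$ and $\eps$, where $1/\eps$ is a positive integer, a randomized algorithm running in time $f(t,1/\eps)\cdot n^{O(\eps^{-1}\log t)}$ outputs a system with $N$ unknowns and an integer $k=(t/\eps)^{O(\log t)}$. With probability $1-o(1)$ the following holds.
\begin{itemize}
\item (YES) If $G$ has a $t$-clique, then the system has a signed solution of weight at most $k$.
\item (NO) Otherwise, its distance is more than $\lceil N^{1-\eps}k\rceil$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $a\le1$ in Hypothesis~\ref{hyp}, and that $t$ is at least a large constant. Apply Theorem~\ref{thm:reduction} with $1/\eps=\lfloor t^{a/3}\rfloor$, followed by Lemma~\ref{lem:transfer}. Then $\log k\le C\log^2t$ for an absolute constant $C$. With $c=a/(4\sqrt C)$ we get $1/\eps(k)\le t^{a/4}\le1/\eps$, so the output satisfies the promise for $\eps(k)$. An algorithm as in the statement would therefore decide $t$-Clique in time $f(t)\cdot n^{O(t^{2a/3}\log t)}$, contrary to the hypothesis.
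\end{proof}

The example after Theorem~\ref{thm:intro-main} follows in the same way, by taking $1/\eps=\lceil C\log^2t\rceil$. The rest of this section proves Theorem~\ref{thm:reduction}.

\subsection{Labels, Cells and Hash Maps}

Let $m=2^L$ be the least power of two that is at least $\binom t2$, and put
\[
J=2L+4,\qquad\alpha=\eps/2,\qquad\beta=\frac{\alpha}{4Jm},\qquad r=\frac{134\kappa J}{\alpha}.
\]
Apply Theorem~\ref{thm:seeded} with this $\beta$ to obtain $Q,S,H_S,\sigma,K$, and assume that its conclusion holds. We may also assume that $G$ has an edge. Since $Q^{2\kappa}\ge n$, each vertex can be encoded by $2\kappa$ elements of $\F_Q$.

\paragraph{Labels.} Identify the first $\binom t2$ indices $i\in[m]$ with the pairs from $[t]$. For such an $i$, let $A_i$ be the set of ways to assign two adjacent vertices to the two members of the pair. For the other $i$, let $A_i$ be a singleton. For each \emph{label} $a_i\in A_i$ we define two polynomials over $\F_Q$; both are zero for the singletons.
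\begin{itemize}
\item The polynomial $g_i(a_i)$ holds the encodings of the two vertices in a range of $4\kappa$ coefficients. These ranges are disjoint for different $i$ and lie in degrees at least $r$.
\item For every $w\in[t]$ and every two pairs $i<i'$ containing $w$, reserve a range of $2\kappa$ coefficients. In it, $h_i(a_i)$ holds the encoding of the vertex that $a_i$ assigns to $w$, and $h_{i'}(a_{i'})$ holds the negative of the encoding of the vertex that $a_{i'}$ assigns to $w$. All other coefficients are zero.
\end{itemize}
All degrees can be kept below $M=r+4\kappa m+2\kappa t^3$. For $I\subseteq[m]$ and $a\in A_I:=\prod_{i\in I}A_i$, write $g_a=\sum_{i\in I}g_i(a_i)$ and $h_a=\sum_{i\in I}h_i(a_i)$. We use two facts.
\begin{itemize}
\item The map $(u,a)\mapsto u+g_a$ is injective on pairs with $\deg u<r$ and $a\in A_I$.
\item $G$ has a $t$-clique if and only if $h_a=0$ for some $a\in A_{[m]}$.
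\end{itemize}

\paragraph{Cells and vectors.} The elements of $[J]$ are called \emph{slots}. An \emph{$I$-cell} is a tuple $\omega=(u,\eta,a,s)$, where
\begin{itemize}
\item the \emph{state} $u\in\F_Q[X]$ has degree less than $r$;
\item $\eta=(\eta_1,\dots,\eta_J)$ consists of \emph{tags} $\eta_j\in\F_Q^3$;
\item $a\in A_I$, and $s\in\F_Q^J$ has one \emph{seed} for each slot.
\end{itemize}
An \emph{$I$-vector} $y$ has one entry for each tuple $(u,\eta,a,v)$ with $v\in S^J$. This entry lies \emph{above} the cell $(u,\eta,a,s)$ with $s_j=\sigma(v_j)$. We let $\supp y$ be the set of cells with a nonzero entry above them, and $\|y\|=|\supp y|$. This quantity satisfies the triangle inequality and is at most the weight of $y$.

\paragraph{Hash maps.} A \emph{key} is either a slot $j$ (a \emph{plain} key) or an ordered pair $(j,j')$ of distinct slots (a \emph{tagged} key). To \emph{hash} the label $a_i$ of a cell with a key, we delete the label and add
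\[
g_i(a_i)\bmod(X-s_j)^r
\]
to the state. If the key is tagged, we also add to $\eta_{j'}$ the values at $s_{j'}$ of the three polynomials $g_i(a_i)$, $g_i(a_i)'$ and $h_i(a_i)$.

For a function $\chi$ from a subset of $I$ to keys, $\Pi_\chi$ hashes each label $a_i$ in its domain with the key $\chi(i)$. We write $B\to\lambda$ for the constant function with value $\lambda$ on $B$, and $\chi+\chi'$ for the union of two functions with disjoint domains. Clearly $\Pi_{\chi+\chi'}=\Pi_\chi\Pi_{\chi'}=\Pi_{\chi'}\Pi_\chi$.

These maps also act on the tuples $(u,\eta,a,v)$, leaving $v$ unchanged. Hence they act linearly on vectors, by summing over preimages. We have $\supp\Pi_\chi y\subseteq\Pi_\chi(\supp y)$, and so $\|\Pi_\chi y\|\le\|y\|$. Moreover, if $\omega$ is the only cell of $\supp y$ with image $\Pi_\chi\omega$, then $\Pi_\chi\omega\in\supp\Pi_\chi y$.

\subsection{The Reduction}

A \emph{block} is a dyadic interval of $[m]$, that is, a node of the complete binary tree with leaves $1,\dots,m$. The complement of a block $B$ is the union of at most $L$ blocks, namely the siblings of $B$ and of its ancestors. A \emph{context} of $B$ is a function $\zeta$ from $[m]\setminus B$ to keys that is constant on each of these siblings. Let $F(\zeta)$ be the set of slots that occur in no key of $\zeta$. We call them \emph{free}. Note that $|F(\zeta)|\ge J-2L=4$.

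The unknowns form one $\{i\}$-vector $x_{i,\zeta}$ for every $i\in[m]$ and every context $\zeta$ of $\{i\}$. The equations are as follows.
\begin{itemize}
\item[(C1)] For each $j\in F(\zeta)$, the vector $x_{i,\zeta}$ vanishes wherever $\eta_j\ne0$. Moreover, fixing all indices except $v_j$ always gives a vector in the kernel of $H_S$.
\item[(C2)] Let $\lambda$ be a key and $\chi=\zeta+(\{i\}\to\lambda)$. The vector $\Pi_{\{i\}\to\lambda}\,x_{i,\zeta}$ is the same for all triples $(i,\zeta,\lambda)$ that give the same function $\chi$. We denote it by $x_\chi$.
\item[(C3)] For $\chi_0=([m]\to(1,2))$, the vector $x_{\chi_0}$ vanishes wherever the third coordinate of $\eta_2$ is nonzero.
\end{itemize}

There are $J^2$ keys, hence $mJ^{2L}$ pairs $(i,\zeta)$. We set
\[
k=mJ^{2L}K^J=(t/\eps)^{O(\log t)},\qquad D=Q^{(1-\alpha)r-2}.
\]
Each pair contributes $Q^{r+3J}|A_i|\,n^{61J}$ unknowns. For large $n$ we get
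\[
Q^r\le N\le Q^rn^{65J}=n^{O(\eps^{-1}\log t)},
\]
and the system can be written down in time polynomial in $N$. Our choice of $r$ gives $Q^{\alpha r}\ge n^{67J}$. Therefore, for large $n$,
\[
2kN/D\le n^{65J+3}Q^{\alpha r}\le Q^{2\alpha r}\le N^\eps.
\]
So in the NO case it suffices to show that the distance is more than $D$.

\textbf{(YES Case)} Let $h_a=0$ with $a\in A_{[m]}$, and let $x_S$ be a signed solution of $H_S$ of weight at most $K$. Define an $[m]$-vector $y$ by $y(0,0,a,v)=\prod_jx_S(v_j)$, with all other entries zero. Put $x_{i,\zeta}=\Pi_\zeta y$.

For a free slot $j$, the map $\Pi_\zeta$ does not depend on $v_j$ and does not change $\eta_j$, which gives (C1). Equation (C2) holds with $x_\chi=\Pi_\chi y$, and (C3) holds because $h_a=0$. Each $x_{i,\zeta}$ is nonzero, has entries in $\{0,\pm1\}$, and has weight at most $K^J$. So we have a signed solution of weight at most $k$.

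\textbf{(NO Case)} Suppose that $G$ has no $t$-clique but the system has a nonzero solution of weight at most $D$. Let
\[
W=\max_{i,\zeta}\|x_{i,\zeta}\|,\qquad\text{so that}\qquad1\le W\le D.
\]
The next three subsections derive a contradiction. We use the quantities
\[
\nu=Q^{-\alpha/2},\qquad\delta_\ell=20^{\ell-L}/4,\qquad\theta_0=Q^{\beta J},\qquad\theta_{\ell+1}=2\theta_\ell^2/\delta_0 .
\]
The $\theta_\ell$ increase, and $2\theta_\ell/\delta_0=(2\theta_0/\delta_0)^{2^\ell}$. Hence $\theta_L=O_t(Q^{\alpha/4})$. For large $n$ we thus have
\begin{equation}\label{eq:params}
\theta_L\le Q,\qquad4\nu\theta_L\le\delta_0,\qquad2rM\lceil Q^{1-\alpha}\rceil\le\nu Q,\qquad4M\lceil2\sqrt Q\rceil\le\nu Q.
\end{equation}

\subsection{Cylinders}

Let $F$ be a set of slots. A set $\cC$ of $I$-cells is an \emph{$F$-cylinder} if, for each $j\in F$, it is closed under changing $s_j$ and all its cells have $\eta_j=0$. Erasing the seeds in $F$ from a cell of $\cC$ gives a \emph{point} of $\cC$. There are $|\cC|/Q^{|F|}$ points. An $F$-cylinder is also an $F'$-cylinder for every $F'\subseteq F$. Hashing with a free slot is almost injective on a cylinder.

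\begin{claim}\label{cl:inj}
Let $\cC$ be an $F$-cylinder of $I$-cells with at most $2QD$ points. Let $j\in F$, $B\subseteq I$ and $\Pi=\Pi_{B\to j}$. At most $2\nu|\cC|$ cells of $\cC$ have the same image under $\Pi$ as another cell of $\cC$. Consequently, $\|y\|\le\|\Pi y\|+2\nu|\cC|$ whenever $\supp y\subseteq\cC$.
\end{claim}

\begin{proof}
Split $\cC$ into classes by fixing everything except the state $u$, the labels $a\in A_B$ and the seed $s_j$. Cells in different classes have different images. A class has the form $U\times\F_Q$, where we identify $(u,a)$ with the polynomial $u+g_a$. The image of a cell has state $(u+g_a)\bmod(X-s_j)^r$.

For $d=\lceil Q^{1-\alpha}\rceil$ we have $|U|\le2QD<d^r/2$. So Lemma~\ref{lem:kt} applies, and by~\eqref{eq:params} its bad sets have size at most $\nu Q$. Among two or more cells with a common image, all but at most one, and thus at least half, have a bad seed. So at most $2\nu Q|U|$ cells of the class collide.
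\end{proof}

Every cylinder to which we apply the claim has at most $2\theta_LW\le2QD$ points.

\subsection{Recovering the Labels of a Block}

The following lemma is the core of the proof. It says that all the vectors belonging to a block are close to hashes of one vector, in which the whole block is in the clear.

\begin{lemma}\label{lem:recover}
For every block $B$ of size $2^\ell$ and every context $\zeta$ of $B$, there is a $B$-vector $y_{B,\zeta}$ with the following properties.
\begin{itemize}
\item[(a)] Its support lies in an $F(\zeta)$-cylinder of size at most $\theta_\ell W$.
\item[(b)] For every $i\in B$ and every context of $\{i\}$ of the form $\zeta+\chi$, we have $\|\Pi_\chi y_{B,\zeta}-x_{i,\zeta+\chi}\|\le\delta_\ell W$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $\ell$. Write $F=F(\zeta)$.

For $B=\{i\}$ take $y_{B,\zeta}=x_{i,\zeta}$, so that (b) is trivial. By (C1), fixing all indices except the $v_j$ with $j\in F$ gives an element of the $|F|$-th tensor power of the kernel of $H_S$. A nonzero such element meets at least $Q^{(1-\beta)|F|}$ tuples of seeds. Indeed, a nonzero line in one direction meets more than $Q^{1-\beta}$ seeds, and we can apply induction to one nonzero slice for each of these seeds. So the smallest $F$-cylinder containing the support has size at most $Q^{\beta J}W$, which is (a).

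Now let $B$ have children $B_1,B_2$ of size $2^\ell$. Write $\delta=\delta_\ell$ and $\theta=\theta_\ell$. For a key $\lambda$ put
\[
\Pi_1^\lambda=\Pi_{B_1\to\lambda},\qquad\Pi_2^\lambda=\Pi_{B_2\to\lambda},\qquad y_1^\lambda=y_{B_1,\,\zeta+(B_2\to\lambda)},\qquad y_2^\lambda=y_{B_2,\,\zeta+(B_1\to\lambda)}.
\]
For any keys $\lambda,\mu$, property (b) and (C2) show that both $\Pi_1^\mu y_1^\lambda$ and $\Pi_2^\lambda y_2^\mu$ are within $\delta W$ of $x_{\zeta+(B_1\to\mu)+(B_2\to\lambda)}$. Hence
\begin{equation}\label{eq:square}
\|\Pi_1^\mu y_1^\lambda-\Pi_2^\lambda y_2^\mu\|\le2\delta W.
\end{equation}
Rename the slots so that $1,2,3\in F$, and abbreviate the key $(2,3)$ to $23$. By (a) there are cylinders of size at most $\theta W$ as follows:
\[
\cZ\supseteq\supp y_2^{1}\ \text{ over }F\setminus\{1\},\qquad\cX\supseteq\supp y_1^{2}\ \text{ over }F\setminus\{2\},\qquad\cX'\supseteq\supp y_1^{23}\ \text{ over }F\setminus\{2,3\}.
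\]
Let $\cX^*$ be the union of $\cX$ with the set obtained from $\cX'$ by resetting $\eta_3$ to zero. It is a $\{1\}$-cylinder of size at most $2\theta W$.

\medskip\noindent\textbf{Step 1: Matching the two halves.}
Call a cell $\omega\in\supp y_2^1$ \emph{matched} if
\begin{itemize}
\item[(i)] no other cell of $\cZ$ has the same image under $\Pi_2^2$;
\item[(ii)] $\Pi_2^2\omega\in\Pi_1^1(\cX)$ and $\Pi_2^{23}\omega\in\Pi_1^1(\cX')$;
\item[(iii)] $\Pi_2^2\omega$ has only one preimage in $\cX^*$ under $\Pi_1^1$.
\end{itemize}
By Claim~\ref{cl:inj} and~\eqref{eq:params}, condition (i) fails for at most $\delta_0W/2$ cells. A cell satisfying (i) does not collide under $\Pi_2^{23}$ either, because resetting $\eta_3$ turns the tagged image into the plain one. Its two images therefore lie in $\supp\Pi_2^2y_2^1$ and $\supp\Pi_2^{23}y_2^1$. By~\eqref{eq:square}, condition (ii) fails for at most $4\delta W$ such cells. By Claim~\ref{cl:inj} for $\cX^*$, condition (iii) fails for at most $\delta_0W$ further cells.

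Let $\omega=(u,\eta,b,s)$ be matched, where $b\in A_{B_2}$. Let $\varphi(\omega)=(u',\eta,a,s)\in\cX$ be the preimage in (iii). By (i), the map $\varphi$ is injective. Define the $B$-cell
\[
\psi(\omega)=\bigl(u-(g_a\bmod(X-s_1)^r),\ \eta,\ (a,b),\ s\bigr).
\]
Then $\Pi_1^1\psi(\omega)=\omega$ and $\Pi_2^2\psi(\omega)=\varphi(\omega)$. Also $\eta_j=0$ for all $j\in F$, since $\omega\in\cZ$ and $\varphi(\omega)\in\cX$.

By (ii), the cell $\Pi_2^{23}\omega$ has a preimage $\varphi'(\omega)\in\cX'$. Resetting its tag $\eta_3$ gives a preimage of $\Pi_2^2\omega$ in $\cX^*$. By (iii), we conclude that
\begin{equation}\label{eq:tag}
\varphi'(\omega)\text{ is }\varphi(\omega)\text{ with }\eta_3\text{ replaced by }\bigl(g_b(s_3),\,g_b'(s_3),\,h_b(s_3)\bigr).
\end{equation}

\medskip\noindent\textbf{Step 2: The right half rarely varies with the seed.}
Let $\xi(\omega)$ be the point of $\cX$ obtained from $\varphi(\omega)$. It retains $s_2$ and the seeds outside $F$.

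The pair $(\xi(\omega),s_1)$ determines $b$. To see this, take two matched cells with the same pair, and change the seeds in $F\setminus\{1,2\}$ of the second to those of the first. The result is still in $\cZ$, and it has the same image under $\Pi_2^2$ as the first cell. By (i) it equals the first cell.

So for each point $\xi$ of $\cX$, the matched cells define a partial function $b_\xi$ from values of $s_1$ to $A_{B_2}$. Its range has at most $Q$ elements. Apply Lemma~\ref{lem:kt} to the polynomials $g_b$ for $b$ in this range, with $r$ replaced by $2$ and $d=\lceil2\sqrt Q\rceil$. By~\eqref{eq:params} we obtain sets $\Bad_\xi(b)$ of size at most $\nu Q$. For a fixed $s_3$, the elements $b$ with $s_3\notin\Bad_\xi(b)$ have distinct pairs $(g_b(s_3),g_b'(s_3))$.

Put $\tau=\delta_0/\theta$. We discard two kinds of matched cells, writing $\xi=\xi(\omega)$.
\begin{itemize}
\item First we discard the cells with $s_3\in\Bad_\xi(b)$. For each $\xi$ and $s_1$ this excludes at most a $\nu$ fraction of the values of $s_3$. Since $\varphi$ is injective, we lose at most $\nu|\cX|\le\delta_0W/4$ cells.
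\item Among the others, we discard those for which $b_\xi$ takes the value $b$ fewer than $\tau Q$ times. By~\eqref{eq:tag}, the point of $\cX'$ obtained from $\varphi'(\omega)$ determines $\xi$, $s_3$ and $(g_b(s_3),g_b'(s_3))$. Since $s_3\notin\Bad_\xi(b)$, it determines $b$. So each point of $\cX'$ accounts for fewer than $\tau Q$ values of $s_1$, and we lose at most $\tau|\cX'|\le\delta_0W$ cells.
\end{itemize}
Define $y=y_{B,\zeta}$ by copying, for every matched cell $\omega$ that remains, the entries of $y_2^1$ above $\omega$ to the entries above $\psi(\omega)$ with the same $v$. All other entries of $y$ are zero. Adding up the losses in Steps 1 and 2 gives
\begin{equation}\label{eq:first}
\|\Pi_1^1y-y_2^1\|\le7\delta W.
\end{equation}

\medskip\noindent\textbf{Step 3: Property (a).}
Let $\cY$ be the smallest $F$-cylinder containing $\supp y$. It has at most $|\cZ|\le\theta W$ points. The point of $\cY$ obtained from $\psi(\omega)$ depends only on $\xi(\omega)$ and $b$, because its state is $u'-(g_b\bmod(X-s_2)^r)$. If $\omega$ remains, then matched cells with the same $\xi$ and $b$ exist for at least $\tau Q$ values of $s_1$. For each of these values, one cell with this point and this $s_1$ is mapped into $\cZ$ by $\Pi_1^1$. Since $\cZ$ is a cylinder over $F\setminus\{1\}$, all such cells are.

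Thus at least $\tau|\cY|$ cells of $\cY$ are mapped into $\cZ$. By Claim~\ref{cl:inj} and~\eqref{eq:params}, at most $2\nu|\cY|\le\tau|\cY|/2$ cells of $\cY$ collide. Hence $|\cY|\le2|\cZ|/\tau\le\theta_{\ell+1}W$.

\medskip\noindent\textbf{Step 4: Property (b).}
We first show that, for $j\in F$ and any key $\lambda$ that does not use $j$,
\begin{equation}\label{eq:spread}
\|\Pi_2^\lambda y-y_1^\lambda\|\le\|\Pi_1^jy-y_2^j\|+3\delta W.
\end{equation}
The vectors $\Pi_2^\lambda y$ and $y_1^\lambda$ are both supported in $\{j\}$-cylinders, of total size at most $2\theta_LW$. Moreover,
\[
\Pi_1^j\bigl(\Pi_2^\lambda y-y_1^\lambda\bigr)=\Pi_2^\lambda\bigl(\Pi_1^jy-y_2^j\bigr)+\bigl(\Pi_2^\lambda y_2^j-\Pi_1^jy_1^\lambda\bigr).
\]
So~\eqref{eq:spread} follows from Claim~\ref{cl:inj}, \eqref{eq:params} and~\eqref{eq:square}. The same inequality holds with the two halves exchanged.

We apply it three times, starting from~\eqref{eq:first}.
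\begin{enumerate}
\item We get $\|\Pi_2^jy-y_1^j\|\le10\delta W$ for all $j\in F\setminus\{1\}$.
\item Since $|F|\ge4$, every key avoids one of these slots. So $\|\Pi_1^\lambda y-y_2^\lambda\|\le13\delta W$ for all keys $\lambda$.
\item In the same way, $\|\Pi_2^\lambda y-y_1^\lambda\|\le16\delta W$ for all keys $\lambda$.
\end{enumerate}
Finally let $i\in B_1$. A context $\zeta+\chi$ of $\{i\}$ has $\chi=(B_2\to\lambda)+\chi'$ for some key $\lambda$. The vector $\Pi_\chi y=\Pi_{\chi'}\Pi_2^\lambda y$ is within $16\delta W$ of $\Pi_{\chi'}y_1^\lambda$, which by induction is within $\delta W$ of $x_{i,\zeta+\chi}$. The case $i\in B_2$ is the same. Since $17\delta\le\delta_{\ell+1}$, this proves (b).
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of the NO case of Theorem~\ref{thm:reduction}]
Apply Lemma~\ref{lem:recover} to $B=[m]$ with the empty context. We get a vector $y$ supported in a $[J]$-cylinder $\cY$ of size at most $\theta_LW$. Some $x_{i,\zeta}$ has $\|x_{i,\zeta}\|=W$, so (b) gives
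\[
\|y\|\ge\|\Pi_\zeta y\|\ge(1-\delta_L)W=3W/4.
\]

On the other hand, $h_a\ne0$ for every $a\in A_{[m]}$, because $G$ has no $t$-clique. Since $\deg h_a<M\le\nu Q$, at most $\nu|\cY|$ cells of $\cY$ have $h_a(s_2)=0$. At most $2\nu|\cY|$ cells of $\cY$ collide under $\Pi_{[m]\to1}$, and the others do not collide under $\Pi_{\chi_0}$ either.

The remaining cells of $\supp y$ are mapped injectively into $\supp\Pi_{\chi_0}y$. In each image the third coordinate of $\eta_2$ is $h_a(s_2)\neq0$. By (C3), these images lie outside $\supp x_{\chi_0}$. But (b) gives $\|\Pi_{\chi_0}y-x_{\chi_0}\|\le\delta_LW$. Therefore
\[
\|y\|\le\delta_LW+3\nu\theta_LW\le(\delta_L+\delta_0)W\le W/2,
\]
a contradiction.
\end{proof}

\section{Conclusion and Open Questions}\label{sec:open}

We have shown that, if $t$-Clique needs time $n^{t^{\Omega(1)}}$, then $k$-\MDP\ has no FPT approximation within $N^{1-\eps(k)}$ for $\eps(k)=2^{-c\sqrt{\log k}}$. We have also determined the exponent up to which $k$-\SVP\ is \W-hard to approximate in each $\ell_p$ norm.

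The main question left open is whether information set decoding is optimal, that is, whether $\mdp_{q,\eps}$ is intractable whenever $k\cdot\eps(k)\to\infty$. We could not prove this even for $\eps(k)=k^{-c}$. In our reduction each of the $O(\log t)$ slots multiplies the parameter by a polynomial. A version with a constant number of slots would reach $k^{-c}$, but our recursion needs new slots at every level.

A second question is whether an explicit $\eps(k)\to0$, such as $1/\log k$, gives a \W-hard problem. The length of our instances exceeds their NO distance by at least a power of $n$. The exponent of the reduction must then grow with $1/\eps$, and this is why we need Hypothesis~\ref{hyp}.

Finally, Section~\ref{sec:main} uses randomness only through Theorem~\ref{thm:seeded}. A deterministic construction of seeded codes would therefore derandomize Theorem~\ref{thm:reduction}.

\appendix
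\section{Limits of Inapproximability}\label{app}

Both arguments in this appendix are adaptations of known ones. The first is information set decoding~\cite{Pra62}; see also~\cite{KS06}.

\begin{proposition}\label{prop:isd}
For $\eps\in[0,1]$, $\mdp_{q,\eps}$ can be solved deterministically in time $3^kN^{\eps k}$ times a polynomial in the input size.
\end{proposition}

\begin{proof}
Partition the coordinates into at most $3N^\eps$ groups of size at most $N^{1-\eps}$. For every choice of at most $k$ groups, test by Gaussian elimination whether a nonzero codeword is supported in their union. Some test succeeds in the YES case. No test succeeds in the NO case, since each union has at most $N^{1-\eps}k$ coordinates.
\end{proof}

The second follows Goldreich and Goldwasser~\cite{GG00}.

\begin{proposition}\label{prop:gg}
For every rational $p\ge1$, the NO instances of $\svp_{p,0}$ have a two-message interactive proof with a randomized FPT verifier.
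\end{proposition}

\begin{proof}
Let $w=\lfloor k^{1/p}\rfloor$. The verifier picks $e$ uniformly from the box $\{0,\dots,w\}^N$, sends a canonical representative of $e$ modulo the lattice, and asks the prover for $e$.

\textbf{(NO Case)} The difference $x$ of two points of the box has $\|x\|_p^p\le Nk$. So distinct points lie in distinct cosets, and the prover can always answer correctly.

\textbf{(YES Case)} Some nonzero lattice vector $x$ has at most $k$ nonzero entries, each of absolute value at most $w$. Hence $e+x$ lies in the box with probability at least $(k+1)^{-k}$. Every coset that meets the box contains a point $e$ of the box with $e+x$ outside it. The success probability of the prover is at most the number of these cosets divided by the size of the box, and so at most $1-(k+1)^{-k}$. Running $2(k+1)^k$ independent copies in parallel brings it below $1/3$.
\end{proof}

\end{document}
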